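\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ee}{\mathsf e}
\newcommand{\dd}{\mathfrak d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\data}{\textnormal{\texttt{data}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}
\title[Gradient integrability for kinetic $p$-Laplace equations]{Higher integrability and Calder\'on--Zygmund estimates for kinetic $p$-Laplace equations in the sharp range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish higher integrability of the velocity gradient for kinetic systems with $p$-growth and measurable coefficients, whose prototype is
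\[
\partial_tu+v\cdot\nabla_xu-\dv_v(|D_vu|^{p-2}D_vu)=-\dv_v(|F|^{p-2}F),\qquad x,v\in\RR^d .
\]
The result holds for all $p>1$ with
\begin{equation}\tag{G}\label{G}
2-\frac{2}{d+1}\le p\le 2+\frac2d .
\end{equation}
In the same range we prove the Calder\'on--Zygmund implication $F\in L^q_{\rm loc}\Rightarrow D_vu\in L^q_{\rm loc}$, $p<q<\infty$, for scalar equations with continuous coefficients, and local boundedness for homogeneous scalar equations. All three statements fail for every $p>1$ outside \eqref{G}, already for the prototype with $F=0$. For \emph{a priori} bounded solutions of homogeneous scalar equations, higher integrability holds for every $p>1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Overview}
Let $\Omega\subset\RR\times\RR^d\times\RR^d$ be open, with points $z=(t,x,v)$, and let $1<p<\infty$. We write $T=\partial_t+v\cdot\nabla_x$, while $D$ and $\dv$ always act in $v$. This paper concerns the kinetic $p$-Laplace equation
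\begin{equation}\label{model}
Tu-\dv(|Du|^{p-2}Du)=0
\end{equation}
and the class of systems
\begin{equation}\label{main}
Tu-\dv A(z,u,Du)=-\dv(|F|^{p-2}F)\qquad\text{in }\Omega
\end{equation}
for $u:\Omega\to\RR^N$. Here $A$ is a Carath\'eodory map such that, for some $0<\nu\le L$,
\begin{equation}\label{growth}
A(z,u,\xi)\cdot\xi\ge\nu|\xi|^p,\qquad |A(z,u,\xi)|\le L|\xi|^{p-1}.
\end{equation}

When nothing depends on $x$, \eqref{main} is a parabolic system, and the integrability of its gradient is described by two classical theorems for $p>2d/(d+2)$. Kinnunen and Lewis \cite{KL} proved that $Du\in L^{p+\varepsilon}_{\rm loc}$ for measurable coefficients. Acerbi and Mingione \cite{AM} proved that $F\in L^q_{\rm loc}$ implies $Du\in L^q_{\rm loc}$ for regular coefficients. For smaller $p$, see \cite{BDGL}.

For kinetic equations the corresponding theory has been developed under quadratic growth. Higher integrability of the gradient is treated in \cite{GIMV,GIM} for linear equations and in \cite{Ultra} for nonlinear ultraparabolic equations. Linear Calder\'on--Zygmund estimates are proved in \cite{DY}, and nonlinear gradient potential estimates in \cite{KLN}. Garain and Nystr\"om \cite[Section 6]{GN} raised the problem of gaining integrability under $p$-growth. The closest result is due to Dietert, Niebel and Zacher \cite{DNZ}. They obtained a gain of integrability for $u$ itself, and local boundedness for homogeneous scalar equations, when
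\begin{equation}\label{DNZrange}
2-\frac{2}{3d+2}<p<2+\frac2d .
\end{equation}
We are not aware of a kinetic counterpart of \cite{KL} or \cite{AM} for any $p\ne2$.

We prove both counterparts and determine the exact range in which they hold. The range is governed by the number
\[
\dd:=\min\{2,p\}-d\,|p-2|,
\]
and \eqref{G} is equivalent to $\dd\ge0$. In contrast with the parabolic case, there is an upper bound on $p$.

For the Calder\'on--Zygmund estimate we take $N=1$ and $A=A(z,\xi)$, and assume in addition that
\begin{equation}\label{mono}
\begin{aligned}
(A(z,\xi)-A(z,\xi'))\cdot(\xi-\xi')&\ge\nu(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
|A(z,\xi)-A(z,\xi')|&\le L(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|,
\end{aligned}
\end{equation}
and that, for a nondecreasing function $\omega$ with $\omega(0+)=0$,
\begin{equation}\label{cont}
|A(t,x,v,\xi)-A(t,x',v',\xi)|\le\omega(|x-x'|+|v-v'|)\,|\xi|^{p-1}.
\end{equation}
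The dependence on $t$ is only measurable.

\subsection{Main results}
Set $s:=\max\{2,p\}$ and $B_r:=(-r,r)^d$. The kinetic cylinders are
\[
Q_r(z_0):=\{z:\ |t-t_0|<r^2,\ x-x_0-(t-t_0)v_0\in B_{r^3},\ v-v_0\in B_r\}.
\]
We abbreviate $\data:=(d,N,p,\nu,L)$. Condition \eqref{growth} is assumed throughout.

\begin{definition}[Weak solution]
Let $F\in L^p_{\rm loc}(\Omega)$. A map $u\in L^s_{\rm loc}(\Omega;\RR^N)$ with $Du\in L^p_{\rm loc}(\Omega)$ is a weak solution if \eqref{main} holds in the sense of distributions.
\end{definition}

\begin{theorem}[Gradient higher integrability]\label{T:HI}
There is $\varepsilon_0=\varepsilon_0(\data)\in(0,1]$ such that the following holds for every weak solution $u$ of \eqref{main} and every $q\in(p,p+\varepsilon_0]$, with $c=c(\data,q)$.

\textup{(A)} If \eqref{G} holds and $F\in L^q_{\rm loc}(\Omega)$, then $Du\in L^q_{\rm loc}(\Omega)$. If moreover $\dd>0$, then for $Q_{2r}(z_0)\Subset\Omega$,
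\begin{equation}\label{estimate}
\fint_{Q_r(z_0)}|Du|^q\le c\Big(1+\fint_{Q_{2r}(z_0)}(|Du|^p+|F|^p)\Big)^{1+\frac{q-p}{\dd}}+c\fint_{Q_{2r}(z_0)}|F|^q .
\end{equation}

\textup{(B)} If $N=1$, $F=0$ and $u$ is locally bounded, then for every $p>1$ and $Q_{2r}(z_0)\Subset\Omega$,
\[
\fint_{Q_r(z_0)}|Du|^q\le c\Big(1+\frac{\|u\|_{L^\infty(Q_{2r}(z_0))}}{r}\Big)^{(q-p)\max\{1,2/p\}}\fint_{Q_{2r}(z_0)}|Du|^p .
\]
\end{theorem}

\begin{theorem}[Calder\'on--Zygmund estimate]\label{T:CZ}
Let $N=1$ and assume \eqref{G}, \eqref{mono} and \eqref{cont}. Let $u$ be a weak solution of \eqref{main} with $F\in L^q_{\rm loc}(\Omega)$, where $p<q<\infty$. Then $Du\in L^q_{\rm loc}(\Omega)$. If $\dd>0$, then \eqref{estimate} holds for $r\le1$ with $c=c(\data,q,\omega)$.
\end{theorem}

\begin{theorem}[Local boundedness]\label{T:B}
Let $N=1$ and $F=0$, and assume \eqref{G}. Then every weak solution of \eqref{main} is locally bounded.
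\end{theorem}

\begin{theorem}[Sharpness]\label{T:S}
Let $p>1$ violate \eqref{G}. Then \eqref{model} has a nonnegative weak solution in $\mathcal O=(0,1)\times\RR^d\times B_1$, with $u\in L^\infty_tL^2_{x,v}\cap L^s(\mathcal O)$ and $Du\in L^p(\mathcal O)$, such that $u\notin L^\infty_{\rm loc}(\mathcal O)$ and $Du\notin L^q_{\rm loc}(\mathcal O)$ for every $q>p$.
\end{theorem}

\begin{remark}
(i) The largest intrinsic cylinder of gradient level $\lambda\ge1$ that fits into a unit cylinder has measure comparable to $\lambda^{\dd-p}$. Filling it with a gradient of size $\lambda$ costs energy $\lambda^{\dd}$. For $\dd<0$ this cost tends to zero, and Theorem \ref{T:S} is obtained by superposing such concentrations.

(ii) The starting point of this paper is the work of Sen and Siltakoski \cite{SS} on parabolic double phase equations, from which we take two ideas. The first is their slanted Steklov average \cite[Section 2.2]{SS}, which averages along lines of a fixed slope $\zeta$. With the slope equal to the velocity variable, it produces our comparison solutions (Lemma \ref{L:exist}). Averaging the energy of a difference of solutions along lines of small slope $\zeta$ gives the reference estimate behind Theorem \ref{T:CZ} (Lemma \ref{L:Lm}). The second idea is to relate the level and the radius of a stopping cylinder by inserting an a priori bound on $u$ into the Caccioppoli inequality \cite[Lemma 3.2 and Section 4.1]{SS}. This removes \eqref{G} in Theorem \ref{T:HI}(B). Here the bound must also be carried down to the stopping radius, which is the role of Lemma \ref{L:osc}.

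(iii) Intrinsic cylinders are due to DiBenedetto \cite{DB}, and the stopping time and comparison scheme comes from \cite{KL,AM}. Lemma \ref{L:glue} rests on H\"ormander's commutator \cite{H}. Lemma \ref{L:SP} takes the place of the Gagliardo--Nirenberg inequality of \cite{DNZ}, which is proved there under \eqref{DNZrange}. Lemma \ref{L:osc} combines De Giorgi's iteration with Maz'ya's truncation argument. Iterated difference estimates as in Lemma \ref{L:Lm} appear in \cite{BLS,KLN}, and boundedness is used to raise gradient integrability in \cite[Chapter VIII]{DB}.

(iv) At the endpoints of \eqref{G}, our bounds in Theorems \ref{T:HI}(A) and \ref{T:CZ} depend on how fast $\int_{\{|Du|>\mu\}}|Du|^p$ tends to zero, and not just on the energy; see \eqref{mu0}. We make no claim about Theorem \ref{T:CZ} for systems, or about Theorem \ref{T:HI}(B) for systems or for $F\ne0$.
\end{remark}

\section{Preliminaries}

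\subsection{Notations and definitions}
(i) Integrals are taken in $z$ unless stated otherwise, and oscillations are essential oscillations. A box is a product of bounded open intervals. Constants $c$ depend on $\data$ unless stated otherwise. A \emph{solution in a cylinder} is a weak solution with $u\in L^s$ and $Du,F\in L^p$ on the whole cylinder. We put
\[
\kappa:=d(p+2),\qquad \fa:=s\dd/p .
\]

(ii) The Galilean group law is $z\circ z'=(t+t',x+x'+t'v,v+v')$. Left and right translations preserve Lebesgue measure, and left translations commute with $T$ and $D$. Let
\[
\mathcal D_{r,\tau}z:=(\tau t,r\tau x,rv),\qquad U_{r,\tau}:=(-\tau,\tau)\times B_{r\tau}\times B_r,\qquad U_{r,\tau}(z):=z\circ U_{r,\tau}.
\]
Directly from the group law,
\begin{equation}\label{product}
U_{r,\tau}\circ U_{r',\tau'}\subset U_{r+r',\tau+\tau'},\qquad U_{r,\tau}^{-1}\subset U_{2r,\tau}.
\end{equation}
Writing $Q_R=Q_R(0)=U_{R,R^2}$, we deduce that
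\begin{equation}\label{inside}
U_{r,\tau}(z)\subset Q_R\qquad\text{if } z\in Q_{R-\delta},\quad R-\delta\ge1,\quad r,\tau\le\delta .
\end{equation}

(iii) The intrinsic cylinders are $Q_{\rho,\lambda}(z):=U_{\rho,\lambda^{2-p}\rho^2}(z)$. For fixed $\lambda$ their measure is proportional to $\rho^{4d+2}$. By \eqref{product},
\begin{equation}\label{engulf}
Q_{\rho',\lambda}(z')\subset Q_{7\rho,\lambda}(z)\qquad\text{if } Q_{\rho',\lambda}(z')\cap Q_{\rho,\lambda}(z)\neq\emptyset\ \text{ and }\ \rho'\le2\rho .
\end{equation}
Hence, for fixed $\lambda$, Vitali's covering lemma holds with enlargement factor $7$, and so does Lebesgue's differentiation theorem.

(iv) The \emph{rescaling at} $(z_0,\rho,\lambda)$ of a solution $u$ is
\[
\hat u(y):=(\lambda\rho)^{-1}u(z_0\circ\mathcal D_{\rho,\lambda^{2-p}\rho^2}\,y).
\]
It solves a system \eqref{main} with the same constants in \eqref{growth} and \eqref{mono}, and \eqref{model} is invariant. The gradient and $F$ are divided by $\lambda$, and $Q_{R\rho,\lambda}(z_0)$ becomes $Q_R$.

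(v) To a height $k>0$ and a size $\sigma>0$ we attach the parameters
\begin{equation}\label{param}
r=\sigma k^{1-s/p},\qquad \tau=\sigma^pk^{2-s},\qquad\lambda=k^{s/p}/\sigma .
\end{equation}
Both $r$ and $\tau$ are nonincreasing in $k$, and
\begin{equation}\label{param2}
r=\frac k\lambda,\qquad\frac\tau r=\frac{k}{\lambda^{p-1}},\qquad\tau=\frac{k^2}{\lambda^p},\qquad k^s=\sigma^p\lambda^p,\qquad\lambda^pr^{2d}\tau^{d+1}=\sigma^\kappa k^{\fa}.
\end{equation}

\subsection{Approximation lemma and energy estimate}

\begin{lemma}[Chain rule]\label{L:chain}
Let $w\in L^s_{\rm loc}$, $Dw\in L^p_{\rm loc}$ and $Tw=\dv S$ with $S\in L^{p'}_{\rm loc}$. Let $\Phi\in C^2(\RR^N)$ have bounded second derivatives, or let $N=1$ and $\Phi(w)=\frac12w_\pm^2$. Then, in distributions,
\[
T\Phi(w)=\dv(\Phi'(w)S)-S\cdot D(\Phi'(w)).
\]
\end{lemma}

\begin{proof}
Mollification in $(t,x)$ commutes with $T$ and $D$. Thus $Tw_\varepsilon=\dv S_\varepsilon$, and $\nabla_{t,x}w_\varepsilon\in L^2_{\rm loc}$. Testing with $\varphi\,\Phi'(w_\varepsilon)$, where $\varphi\in C_c^\infty$, gives the identity for $w_\varepsilon$ and $S_\varepsilon$. We may let $\varepsilon\to0$, because $\Phi(w_\varepsilon)\to\Phi(w)$ in $L^1_{\rm loc}$, and $\Phi'(w_\varepsilon)\to\Phi'(w)$ in $L^p_{\rm loc}$ together with its $v$-gradient.
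\end{proof}

\begin{lemma}[Caccioppoli inequality]\label{L:cacc}
Let $u$ be a solution in $Q_2$, let $1\le R-\delta<R\le2$ and $\ell\in\RR^N$. Then $w=u-\ell$ satisfies
\[
\int_{Q_{R-\delta}}|Dw|^p\le c\int_{Q_R}\Big(\frac{|w|^p}{\delta^p}+\frac{|w|^2}{\delta}+|F|^p\Big).
\]
If $N=1$, the same holds for $w=(u-\ell)_\pm$.
\end{lemma}

\begin{proof}
Choose $\eta\in C_c^\infty(Q_R;[0,1])$ with $\eta=1$ on $Q_{R-\delta}$ and $|D\eta|+|T\eta|\le c/\delta$. Testing the identity for $T(\frac12|w|^2)$ with $\eta^p$ yields
\[
\nu\int|Dw|^p\eta^p\le\int|F|^{p-1}|Dw|\eta^p+\frac c\delta\int(|Dw|+|F|)^{p-1}|w|\eta^{p-1}+\frac c\delta\int_{Q_R}|w|^2 .
\]
Young's inequality gives the claim.
\end{proof}

\subsection{Slanted Steklov average}
We use the average of \cite{SS} backwards in time and with slope $v$:
\[
[f]_h(t,x,v):=\frac1h\int_0^hf(t-\sigma,x-\sigma v,v)\,d\sigma .
\]
It turns $T$ into a difference quotient, and convexity gives a one-sided chain rule:
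\begin{equation}\label{stek}
T[f]_h=\frac{f(t,x,v)-f(t-h,x-hv,v)}{h},\qquad f\,T[f]_h\ge\tfrac12T[f^2]_h .
\end{equation}

\begin{lemma}[Existence]\label{L:exist}
Let $\mathcal O=(t_0,t_1)\times\RR^d\times B_R$, $g\in L^{s'}(\mathcal O)$ and $0\le b\in L^p(\mathcal O)$. Let $\mathcal A:\mathcal O\times\RR^d\to\RR^d$ be a Carath\'eodory map, monotone in $\xi$, with
\[
\mathcal A(z,\xi)\cdot\xi\ge c^{-1}|\xi|^p-b^p,\qquad|\mathcal A(z,\xi)|\le c(|\xi|+b)^{p-1}.
\]
Then there is $f\in L^\infty_tL^2_{x,v}\cap L^p_{t,x}W^{1,p}_0(B_R)$ with $Tf=\dv\mathcal A(z,Df)+g$ in $\mathcal O$. With $\chi:=t_1-t$, it satisfies
\begin{equation}\label{identity}
\frac12\int_{\mathcal O}\tilde f^2+\int_{\mathcal O}\chi\,\mathcal A(z,Df)\cdot D\tilde f=\int_{\mathcal O}\chi g\tilde f\qquad\text{for }\tilde f=f\text{ and }\tilde f=\min\{f,0\}.
\end{equation}
\end{lemma}

\begin{proof}
For $0<h<1$ put $f_h=0$ for $t\le t_0$ and solve
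\begin{equation}\label{scheme}
T[f_h]_h=\dv\mathcal A(z,Df_h)+g\qquad\text{in }\mathcal O
\end{equation}
successively on time slabs of length $h$. On each slab the shifted term in \eqref{stek} is known. The operator $f\mapsto f/h-\dv\mathcal A(z,Df)$ is bounded, continuous, monotone and coercive on the separable reflexive space $L^2\cap L^p_{t,x}W^{1,p}_0$. It therefore maps onto the dual space \cite[Chapter 2, Theorem 2.1]{Lions}, which contains $L^2+L^{s'}$. So $f_h$ exists.

Testing \eqref{scheme} with $f_h$ and using \eqref{stek}, we get
\[
\sup_{t\le t_1}\frac1h\int_{t-h}^t\|f_h(t')\|_{L^2_{x,v}}^2\,dt'+\int_{\mathcal O}|Df_h|^p\le c\int_{\mathcal O}b^p+c\|g\|_{s'}\|f_h\|_s .
\]
The left side controls $\|f_h\|_s^s$, through its first term if $s=2$ and through Poincar\'e's inequality in $v$ if $s=p$. Hence it is bounded. Along a subsequence, $f_h\rightharpoonup f$ in $L^2\cap L^p_{t,x}W_0^{1,p}$ and $\mathcal A(z,Df_h)\rightharpoonup\bar{\mathcal A}$ in $L^{p'}$. Moreover $f\in L^\infty_tL^2_{x,v}$, and $Tf=\dv\bar{\mathcal A}+g$ for $t<t_1$ when all functions are extended by zero to $t\le t_0$.

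Mollify this equation in $(t,x)$ as in Lemma \ref{L:chain}, and test with $(t_1'-t)_+f_\varepsilon$ or $(t_1'-t)_+\min\{f_\varepsilon,0\}$, where $t_1'<t_1$. Letting $\varepsilon\to0$ and $t_1'\to t_1$ gives \eqref{identity} with $\bar{\mathcal A}$ in place of $\mathcal A(z,Df)$. On the other hand, testing \eqref{scheme} with $\chi f_h$ gives
\[
\int_{\mathcal O}\chi\,\mathcal A(z,Df_h)\cdot Df_h\le\int_{\mathcal O}\chi gf_h-\frac12\int_{\mathcal O\cap\{t<t_1-h\}}f_h^2 .
\]
So the upper limit of the left side is at most $\int\chi\bar{\mathcal A}\cdot Df$. By monotonicity,
\[
\int_{\mathcal O}\chi\,(\bar{\mathcal A}-\mathcal A(z,\xi))\cdot(Df-\xi)\ge0\qquad\text{for all }\xi\in L^p(\mathcal O;\RR^d).
\]
Taking $\xi=Df\pm\varepsilon\xi'$ and $\varepsilon\to0$ (Minty's argument) shows that $\bar{\mathcal A}=\mathcal A(z,Df)$.
\end{proof}

\subsection{Sobolev--Poincar\'e inequality}
In the next two lemmas $w$ may be vector valued, $w,Dw,S,g$ are integrable on an open set $\mathcal O$, and $Tw=\dv S+g$ there.

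\begin{lemma}[Gluing lemma]\label{L:glue}
Let $\mathcal B\subset\mathcal O$ be a box and let $\psi\in C_c^\infty(\mathcal B)$ have integral zero. Then
\[
\Big|\int w\psi\Big|\le c(\mathcal B)\|\psi\|_{C^2}\int_{\mathcal B}(|Dw|+|S|+|g|).
\]
\end{lemma}

\begin{proof}
Integrating in one variable at a time, write $\psi=\partial_t\psi_0+\dv_x\psi_1+\dv\psi_2$, with $\psi_i\in C_c^\infty(\mathcal B)$ and $\|\psi_i\|_{C^2}\le c(\mathcal B)\|\psi\|_{C^2}$. Put $\psi_3=\psi_1-v\psi_0$. Since $\partial_{x_i}=\partial_{v_i}T-T\partial_{v_i}$, we have
\[
\psi=T\varphi+\dv\varphi',\qquad\varphi:=\psi_0-\dv\psi_3,\qquad\varphi':=\psi_2+T\psi_3 .
\]
Therefore $\int w\psi=\int(S\cdot D\varphi-g\varphi-Dw\cdot\varphi')$.
\end{proof}

Fix $0\le\eta_0\in C_c^\infty(Q_1)$ with integral one, and define
\[
M_{r,\tau}w(z):=\int w(z\circ\mathcal D_{r,\tau}y)\eta_0(y)\,dy,\qquad\Gamma_{r,\tau}:=r|Dw|+\frac\tau r|S|+\tau|g| .
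\]

\begin{lemma}\label{L:means}
Let $E$ be measurable, with $U_{r,\tau}(z)\subset\mathcal O$ for all $z\in E$. If $r'/r$ and $\tau'/\tau$ lie in $[2^{-s},1]$, then
\begin{equation}\label{step}
|M_{r,\tau}w(z)-M_{r',\tau'}w(z)|\le c\fint_{U_{r,\tau}(z)}\Gamma_{r,\tau}\qquad\text{for }z\in E .
\end{equation}
Moreover, there is $c_P=c_P(\data)$ such that for every $\ell\ge0$,
\begin{equation}\label{poinc}
\int_E\big(|w-M_{r,\tau}w|-c_P\ell\big)_+\le c_P\int_{\mathcal O}(\Gamma_{r,\tau}-\ell)_+ .
\end{equation}
\end{lemma}

\begin{proof}
The function $y\mapsto w(z\circ\mathcal D_{r,\tau}y)$ has gradient $rDw$, flux $\frac\tau rS$ and source $\tau g$. Lemma \ref{L:glue} on $Q_1$, applied to the difference of the two kernels, gives \eqref{step}.

Now sum \eqref{step} along $(r_j,\tau_j)=(2^{-j}r,4^{-j}\tau)$. We have $\Gamma_{r_j,\tau_j}\le2^{-j}\Gamma_{r,\tau}$, and $M_{r_j,\tau_j}w\to w$ in $L^1_{\rm loc}$. So for a.e.\ $z\in E$,
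\[
|w-M_{r,\tau}w|(z)\le2c\ell+c\sum_{j\ge0}2^{-j}\fint_{U_{r_j,\tau_j}}(\Gamma_{r,\tau}-\ell)_+(z\circ y)\,dy .
\]
Integration in $z$ proves \eqref{poinc}, as right translations preserve the measure.
\end{proof}

\begin{lemma}[Sobolev--Poincar\'e inequality]\label{L:SP}
Let $w\in L^1(Q_4)$ satisfy $Tw=\dv S$ in $Q_4$, with $\mathsf E:=\int_{Q_4}(|Dw|^p+|S|^{p'})\le1$. Assume either \eqref{G} or $\osc_{Q_4}w\le16$. Then $\bar w:=M_{1,1}w(0)$ satisfies
\[
\int_{Q_2}\big(|w-\bar w|^p+|w-\bar w|^2\big)\le c\int_{Q_4}(|Dw|+|S|)+c\,\mathsf E^{1+p/\kappa}.
\]
\end{lemma}

\begin{proof}
For $z\in Q_2$, Lemma \ref{L:glue} with $\psi=\eta_0(z^{-1}\circ\cdot)-\eta_0$ gives
\begin{equation}\label{unit}
|M_{1,1}w(z)-\bar w|\le c\int_{Q_4}(|Dw|+|S|)\le c .
\end{equation}
Together with \eqref{poinc} for $\ell=0$, this yields
\[
\int_{Q_2}|w-\bar w|\le c\int_{Q_4}(|Dw|+|S|).
\]
The lemma follows if $\osc_{Q_4}w\le16$ or $\mathsf E=0$. In the remaining case $\fa\ge0$, and it suffices to find $c_1\ge1$ with
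\begin{equation}\label{tail}
\sum_{k=1,2,4,\dots}k^s\,|Q_2\cap\{|w-\bar w|>c_1k\}|\le c\,\mathsf E^{1+p/\kappa}.
\end{equation}

Let $\sigma_0\le1$ be the power of $2$ with $(\sigma_0/2)^\kappa<\mathsf E\le\sigma_0^\kappa$. For $\sigma_0\le\sigma\le1$ and $k\ge1$, take $r,\tau,\lambda$ from \eqref{param} and write $M^{\sigma,k}=M_{r,\tau}$. Then $r,\tau\le1$, and \eqref{param2} gives
\[
\Gamma_{r,\tau}=k\Big(\frac{|Dw|}{\lambda}+\frac{|S|}{\lambda^{p-1}}\Big),\qquad\lambda^p|U_{r,\tau}|\ge\sigma^\kappa .
\]
By H\"older's inequality, for $z\in Q_2$,
\[
\fint_{U_{r,\tau}(z)}\Gamma_{r,\tau}\le k\big((\sigma_0/\sigma)^{\kappa/p}+(\sigma_0/\sigma)^{\kappa/p'}\big).
\]
Start from $(\sigma,k)=(1,1)$, halve $\sigma$ until it equals $\sigma_0$, and then double $k$. The errors \eqref{step} form two geometric sums. With \eqref{unit} we obtain
\[
|M^{\sigma_0,k}w-\bar w|\le c_2k\qquad\text{on }Q_2,\quad k=1,2,4,\dots
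\]
Put $c_1=c_2+2c_P+1$ and apply \eqref{poinc} with $\sigma=\sigma_0$ and $\ell=2k$. Since $k^s=\sigma_0^p\lambda^p$,
\[
k^s|Q_2\cap\{|w-\bar w|>c_1k\}|\le c_P\sigma_0^p\Big(\lambda^{p-1}\int_{Q_4\cap\{|Dw|>\lambda\}}|Dw|+\lambda\int_{Q_4\cap\{|S|>\lambda^{p-1}\}}|S|\Big).
\]
The values of $\lambda$ form a geometric sequence. Hence the right sides add up to at most $c\sigma_0^p\mathsf E$, which is \eqref{tail}.
\end{proof}

\subsection{Further auxiliary lemmas}
Both lemmas of this subsection concern $N=1$ and $F=0$.

\begin{lemma}[Oscillation lemma]\label{L:osc}
There is $\ee_1=\ee_1(\data)\in(0,1)$ with the following property. Let $u$ be a solution in $Q_4$ with $\fint_{Q_4}|Du|^p\le\ee_1$. Assume either \eqref{G} or $\osc_{Q_4}u\le4$. Then $\osc_{Q_1}u\le1$.
\end{lemma}

\begin{proof}
Let $w=u-M_{1,1}u(0)$. We show that $w\le\frac12$ in $Q_1$; the same argument applies to $-w$. Put
\[
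\ell_n=\tfrac12-2^{-n-1},\qquad R_n=1+2^{-n},\qquad Y_n=\int_{Q_{R_n}}(w-\ell_n)_+^s .
\]
By Lemma \ref{L:SP}, $Y_0$ is as small as we wish if $\ee_1$ is small. Fix $n$ with $Y_n>0$, and let $R'=R_{n+1}+2^{-n-2}$ and $y=(w-\ell_n-2^{-n-3})_+$. Lemma \ref{L:cacc} gives
\begin{equation}\label{DGenergy}
\int_{Q_{R'}}|Dy|^p\le c^{n+1}Y_n .
\end{equation}

Let $\mathcal K$ be the set of powers of $2$ with $k\ge2^{-n-3}$. If \eqref{G} fails, then $y\le4$, and we keep only those with $k\le4$. In both cases
\begin{equation}\label{krange}
k^{-\fa}+k^{1-s/p}+k^{2-s}\le c^{n+1}\qquad\text{for }k\in\mathcal K .
\end{equation}
Fix $\beta\in C^\infty(\RR;[0,1])$ with $\beta=0$ on $(-\infty,\frac12]$ and $\beta=1$ on $[1,\infty)$, and set $w_k=k\beta(y/k)$. By Lemma \ref{L:chain},
\[
Tw_k=\dv\big(\beta'(y/k)A\big)-k^{-1}\beta''(y/k)\,A\cdot Du .
\]
Take $r,\tau,\lambda$ from \eqref{param}, with $\sigma$ to be chosen. By \eqref{param2}, the quantity $\Gamma_{r,\tau}$ associated with $w_k$ satisfies
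\[
\Gamma_{r,\tau}\le ck(X+X^{p-1}+X^p),\qquad X:=\lambda^{-1}|Dy|\,\mathbf 1_{\{k/2<y<k\}} .
\]
In particular $(\Gamma_{r,\tau}-k/(4c_P))_+\le ckX^p$. If $r,\tau\le2^{-n-2}$, then \eqref{inside} and Chebyshev's inequality give, on $Q_{R_{n+1}}$,
\[
M_{r,\tau}w_k\le\frac{ck\,Y_n}{k^sr^{2d}\tau^{d+1}}=\frac{ck\,Y_n}{\sigma^{\kappa+p}k^{\fa}}\le\frac{c_3^{n+1}Y_n}{\sigma^{\kappa+p}}\,k .
\]
We define $\sigma$, independently of $k$, by $\sigma^{\kappa+p}=2c_3^{n+1}Y_n$. By \eqref{krange}, the condition $r,\tau\le2^{-n-2}$ then holds for all $k\in\mathcal K$, provided $Y_n\le b^{-n-1}$ with $b=b(\data)$ large.

Under this proviso $w_k-M_{r,\tau}w_k\ge k/2$ on $Q_{R_{n+1}}\cap\{y\ge k\}$. So \eqref{poinc} with $\ell=k/(4c_P)$ gives
\[
k^s|Q_{R_{n+1}}\cap\{y\ge k\}|\le ck^s\int_{Q_{R'}}X^p=c\sigma^p\int_{Q_{R'}\cap\{k/2<y<k\}}|Dy|^p .
\]
We sum over $k\in\mathcal K$, use \eqref{DGenergy}, and note that $w>\ell_{n+1}$ means $y>2^{-n-3}$. After enlarging $b$, we have shown that
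\[
Y_n\le b^{-n-1}\quad\Longrightarrow\quad Y_{n+1}\le b^{n+1}Y_n^{1+\alpha},\qquad\alpha:=\frac{p}{\kappa+p}.
\]
If $Y_0^\alpha\le b^{-1-1/\alpha}$, induction gives $Y_n\le Y_0b^{-n/\alpha}$ for all $n$. Hence $w\le\frac12$ in $Q_1$.
\end{proof}

\begin{lemma}[Reference estimate]\label{L:Lm}
Let $A=A(t,\xi)$ satisfy \eqref{mono}, and let $u$ be a solution in $Q_2$ with $|u|\le1$. Then $\int_{Q_1}|Du|^m\le c(\data,m)$ for every $m\in[p,\infty)$.
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|_k$ is an $L^k$ norm on a compact subset of $Q_2$. Each inequality holds for any such set on the left, a slightly larger set on the right, and all sufficiently small increments. Constants may also depend on these sets and on $k$.

Put $\iota=s-p\in[0,1)$ and fix $\theta=\theta(p)$ with $1-1/s<\theta<1/(1+\iota)$. Assume that $\|Du\|_k\le c$ for some $k\ge p$, which is true for $k=p$ by Lemma \ref{L:cacc}. It suffices to show that $k$ can be increased by at least a fixed amount depending only on $p$.

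\textbf{Step 1: A slanted energy inequality.} For small $\zeta\in\RR^d\setminus\{0\}$ and $|\sigma|<1$ let
\[
u_\sigma(t,x,v)=u(t,x+\sigma\zeta,v+\zeta),\qquad W=W_\sigma=u_\sigma-u,\qquad\langle W\rangle=(|\zeta|^2+W^2)^{1/2}.
\]
As functions of $(\sigma,z)$, both $u_\sigma$ and $u$ solve $(\partial_\sigma+T)w=\dv A(t,Dw)$. Lemma \ref{L:chain} holds for $\partial_\sigma+T$ with the same proof. We apply it to the bounded pair $(u_\sigma,u)$ and
\[
\Phi=\phi(W)P,\qquad\phi(W)=\langle W\rangle^k,\qquad P=K+u_\sigma^2+u^2,
\]
with $K\ge1$ to be chosen. Write $A_\sigma=A(t,Du_\sigma)$ and $A=A(t,Du)$. Then $(\partial_\sigma+T)\Phi=\dv J-I$, where
\begin{align*}
J&=\phi'P(A_\sigma-A)+2\phi\,(u_\sigma A_\sigma+uA),\\
I&=\phi''P(A_\sigma-A)\cdot DW+2\phi\,(A_\sigma\cdot Du_\sigma+A\cdot Du)\\
&\qquad+\phi'(A_\sigma-A)\cdot DP+2\phi'(u_\sigma A_\sigma+uA)\cdot DW .
\end{align*}
Let $Z=|Du_\sigma|+|Du|$ and
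\[
E=E_\sigma=E'+E'',\qquad E'=\langle W\rangle^{k-2}Z^{p-2}|DW|^2,\qquad E''=\langle W\rangle^kZ^p,
\]
with $E'=0$ where $Z=0$. Since $\phi''\ge c^{-1}\langle W\rangle^{k-2}$ and $|\phi'|\le k\langle W\rangle^{k-1}$, condition \eqref{mono} gives
\[
I\ge c^{-1}(KE'+E'')-c\sqrt{E'E''},
\]
with $c$ independent of $K$. We fix $K$ so large that $I\ge E/c$. Next,
\[
|J|\le c\langle W\rangle^{k-1}Z^{p-2}|DW|+c\langle W\rangle^kZ^{p-1}\le cE^{1/p'}\langle W\rangle^{(k-\iota)/p}.
\]
Indeed, $\langle W\rangle\le3$, and the second product equals $(E'')^{1/p'}\langle W\rangle^{k/p}$. For $p\ge2$ the first product equals $(E')^{1/2}(E'')^{(p-2)/(2p)}\langle W\rangle^{k/p}$. For $p<2$ it is at most $(E')^{1/p'}\langle W\rangle^{(k-\iota)/p}$, because $|DW|\le Z$.

Test with $\eta^p$, where $\eta=\eta(z)$ is a cutoff function, use Young's inequality, and integrate over $0<\sigma<\tau<1$. The function $\sigma\mapsto\int\Phi\eta^p$ is continuous, and $\|\langle W_0\rangle\|_k\le c|\zeta|$. We obtain
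\begin{equation}\label{slanted}
\|W_\tau\|_k^k+\int_0^\tau\|E_\sigma\|_1\,d\sigma\le c|\zeta|^k+c\tau\big(|\zeta|+\varpi(\tau|\zeta|)\big)^{k-\iota},
\end{equation}
where $\varpi(\varrho):=\sup_{|y|\le\varrho}\|u(t,x+y,v)-u(t,x,v)\|_k$.

\textbf{Step 2: Differences in $x$.} We claim that $\varpi(\varrho)\le c\varrho^\theta$. Suppose that $\varpi(\varrho)\le c\varrho^\vartheta$ for some $\vartheta\in[0,\theta]$; this is trivial for $\vartheta=0$. Given $|y|=\varrho$, take $\tau=\varrho^{1-\theta}$ and $\zeta=y/\tau$. Then $\|u(t,x+y,v)-u\|_k\le\|W_\tau\|_k+c|\zeta|$, so \eqref{slanted} implies
\[
\varpi(\varrho)^k\le c\varrho^{\theta k}+c\varrho^{1-\theta+\vartheta(k-\iota)} .
\]
Thus $\vartheta$ may be replaced by $\min\{\theta,\vartheta+(1-\theta(1+\iota))/k\}$. The claim follows after finitely many repetitions.

\textbf{Step 3: Differences in $v$.} Take $\tau=|\zeta|$ in \eqref{slanted}. As $2\theta>1$, we have $\varpi(|\zeta|^2)\le c|\zeta|$, and the slanted average of the energy satisfies
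\[
\frac1\tau\int_0^\tau\|E_\sigma\|_1\,d\sigma\le c|\zeta|^{k-1}.
\]
Choose $\sigma\in(0,|\zeta|)$ with $\|E_\sigma\|_1\le c|\zeta|^{k-1}$, and let $k_1=k+s-2\ge p$. Then $|W|^{k_1-p}|DW|^p\le E$. For $p\ge2$ this follows from $|DW|\le Z$, and for $p<2$ from the identity $\langle W\rangle^{k-p}|DW|^p=(E')^{p/2}(E'')^{1-p/2}$.

Hence $V=|W|^{k_1/p-1}W$ satisfies $\|DV\|_p^p\le c|\zeta|^{k-1}$. With $\Delta_\zeta w=w(t,x,v+\zeta)-w$, it follows that
\[
\|\Delta_\zeta W_\sigma\|_{k_1}^{k_1}\le c\|\Delta_\zeta V\|_p^p\le c|\zeta|^{k+p-1}.
\]
Also $W_0=\Delta_\zeta u$, and $\|W_\sigma-W_0\|_{k_1}^{k_1}\le c|\zeta|^{2\theta k}$ by Step 2 and the boundedness of $u$. Therefore
\[
\|\Delta_\zeta^2u\|_{k_1}^{k_1}\le c|\zeta|^{k_2},\qquad k_2:=\min\{k+p-1,2\theta k\}.
\]
The choice of $\theta$ ensures that
\[
k_2-k_1\ge\min\{1,\ p-1,\ (2\theta-1)p-(s-2)\}>0 .
\]
Let $k'=(k_1+k_2)/2$. Since $u$ is bounded, $\|\Delta^2_\zeta u\|_{k'}\le c|\zeta|^{k_2/k'}$, where $k_2/k'>1$. The identity $2\Delta_\zeta=\Delta_{2\zeta}-\Delta_\zeta^2$ gives, with the same compact set on both sides,
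\[
\frac{\|\Delta_\zeta u\|_{k'}}{|\zeta|}\le\frac{\|\Delta_{2\zeta}u\|_{k'}}{|2\zeta|}+c|\zeta|^{k_2/k'-1}.
\]
Iterating until the increment reaches a fixed size, we find $\|\Delta_\zeta u\|_{k'}\le c|\zeta|$. So $\|Du\|_{k'}\le c$, as required.
\end{proof}

\section{Reverse H\"older inequalities}
We state both inequalities at unit scale and in terms of level sets, which is the form used in Section \ref{S:proof}.

\subsection{Measurable coefficients}

\begin{lemma}\label{L:RH}
There is $\ee_2=\ee_2(\data)\in(0,1)$ such that for every $\ee\in(0,\ee_2]$ there are constants $K\ge2/\ee$ and $c$, depending on $\data$ and $\ee$, with the following property. Let $u$ be a solution in $Q_4$, and assume either \eqref{G} or $\osc_{Q_4}u\le16$. If $G=\max\{|Du|,|F|\}$ satisfies
\[
\fint_{Q_4}G^p\le\ee=\fint_{Q_1}G^p,
\]
then
\[
1\le c\int_{Q_4\cap\{1/K<G\le K\}}G^p+c\int_{Q_4\cap\{|F|>1/K\}}|F|^p .
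\]
\end{lemma}

\begin{proof}
We have $Tu=\dv S$ with $|S|\le cG^{p-1}$. For small $\ee$, Lemmas \ref{L:cacc} and \ref{L:SP} give
\[
\ee\le c\int_{Q_4}(G+G^{p-1}+|F|^p)+c\,\ee^{1+p/\kappa},
\]
with $c=c(\data)$. We choose $\ee_2$ so that the last term is at most $\ee/2$. The integral of $G+G^{p-1}$ over $\{G\le1/K\}\cup\{G>K\}$ and that of $|F|^p$ over $\{|F|\le1/K\}$ are at most $c(K^{-1}+K^{1-p})$. For large $K$ they contribute at most $\ee/4$. On $\{1/K<G\le K\}$ we have $G+G^{p-1}\le c(K)G^p$.
\end{proof}

\subsection{Continuous coefficients}

\begin{lemma}\label{L:CZ}
Let $N=1$ and assume \eqref{G} and \eqref{mono}. There is $\ee_3=\ee_3(\data)\in(0,1)$ such that for all $m>p$ and $K\ge2$ there are $\Lambda\ge1$ and $\omega_0\in(0,1)$, depending on $\data,m,K$, with the following property. Let $u$ be a solution in $Q_{16}$ and put $G=\max\{|Du|,\Lambda|F|\}$. If
\[
\fint_{Q_{16}}G^p\le\ee_3\qquad\text{and}\qquad|A(z,\xi)-A(t,0,0,\xi)|\le\omega_0|\xi|^{p-1}\ \text{ in }Q_{16},
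\]
then
\[
\int_{Q_1\cap\{|Du|>K\}}|Du|^p\le c(\data,m)K^{p-m}.
\]
\end{lemma}

\begin{proof}
Let $A_0(t,\xi)=A(t,0,0,\xi)$ and $S=A(z,Du)-|F|^{p-2}F$. Extend $Du$, $S$ and $G$ by zero to $\mathcal O=(-256,256)\times\RR^d\times B_{16}$. Let $f$ be given by Lemma \ref{L:exist} for $\mathcal A(z,\xi)=A_0(t,Du+\xi)-S$ and $g=0$. Then $w=u+f$ solves $Tw=\dv A_0(t,Dw)$ in $Q_{16}$.

By \eqref{identity} we have $\int\chi\,\mathcal A(z,Df)\cdot Df\le0$, so coercivity gives $\int\chi|Df|^p\le c$. Moreover $|S-A_0(t,Du)|\le(\omega_0+\Lambda^{1-p})G^{p-1}$. Hence \eqref{mono} yields
\[
\nu\int\chi\,(|Du|+|Du+Df|)^{p-2}|Df|^2\le\int\chi\,|S-A_0(t,Du)||Df|\le c(\omega_0+\Lambda^{1-p}).
\]
Using H\"older's inequality if $p<2$, and $\chi\ge1$ on $Q_8$, we infer that
\[
\int_{Q_8}|Df|^p\le c(\omega_0+\Lambda^{1-p})^{\min\{1,p/2\}}.
\]
Choose $\Lambda$ and $\omega_0$ so that the right side is at most $\min\{\ee_3,K^{p-m}\}$.

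Then $\fint_{Q_8}|Dw|^p\le c\,\ee_3$, and we fix $\ee_3$ so that this is at most $\ee_1$. Lemma \ref{L:osc}, applied to the rescaling at $(0,2,1)$, gives $\osc_{Q_2}w\le2$. After subtracting a constant from $w$, Lemma \ref{L:Lm} gives $\int_{Q_1}|Dw|^m\le c(\data,m)$. It remains to integrate the inequality
\[
|Du|^p\,\mathbf 1_{\{|Du|>K\}}\le2^p|Df|^p+2^mK^{p-m}|Dw|^m,
\]
which follows from $|Du|\le2\max\{|Df|,|Dw|\}$.
\end{proof}

\section{Proofs of Theorems \ref{T:HI}, \ref{T:CZ} and \ref{T:B}}\label{S:proof}
By rescaling at $(z_0,r,1)$, we may assume that $u$ is a solution in $Q_2$. For $r\le1$ this preserves \eqref{cont}. We distinguish two cases:
\begin{itemize}
\item[(A)] \eqref{G} holds;
\item[(B)] $N=1$, $F=0$ and $u$ is bounded in $Q_2$.
\end{itemize}
Let $\ee$ be the smallest of $\ee_1,\ee_2$ and, in case (A), $\ee_3$. Put $\gamma=(\ee/2)^{1/p}$. For a parameter $\Lambda\ge1$ set $G=\max\{|Du|,\Lambda|F|\}$ and
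\[
\Psi(\mu,R):=\int_{Q_R\cap\{G>\mu\}}G^p,\qquad\Theta(\mu):=\int_{Q_2\cap\{\Lambda|F|>\mu\}}(\Lambda|F|)^p .
\]

\subsection{Stopping time argument}
Let $\mu\ge1$ and $1\le R-\delta<R\le2$. The starting condition is
\begin{equation}\label{start}
\begin{cases}
\Psi(\mu,R)\le c_*\delta^{4d+2}\mu^{\dd}&\text{in case (A)},\\
\|u\|_{L^\infty(Q_2)}\le c_*\delta\mu^{\min\{1,p/2\}}&\text{in case (B)}.
\end{cases}
\end{equation}
For $\lambda\ge1$ let $\rho_\lambda:=\frac\delta2\lambda^{(p-s)/2}$. By \eqref{inside}, $Q_{2\rho_\lambda,\lambda}(z)\subset Q_R$ for every $z\in Q_{R-\delta}$. A direct computation gives
\begin{equation}\label{volume}
\lambda^p|Q_{\rho_\lambda,\lambda}|=c(d)\,\delta^{4d+2}\lambda^{\dd},\qquad\lambda\rho_\lambda=\tfrac\delta2\lambda^{\min\{1,p/2\}}.
\end{equation}

\begin{lemma}\label{L:stop}
There is $c_*=c_*(\data)>0$ such that \eqref{start} and $\lambda\ge\mu/\gamma$ imply
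\begin{equation}\label{top}
\fint_{Q_{\rho,\lambda}(z)}G^p<\ee\lambda^p\qquad\text{for } z\in Q_{R-\delta},\quad \rho_\lambda/112\le\rho\le\rho_\lambda .
\end{equation}
Moreover, for a.e.\ $z\in Q_{R-\delta}\cap\{G>\lambda\}$ there is $\rho_z\in(0,\rho_\lambda/112)$ with
\begin{equation}\label{stop}
\fint_{Q_{\rho,\lambda}(z)}G^p\le\ee\lambda^p=\fint_{Q_{\rho_z,\lambda}(z)}G^p\qquad\text{for }\rho_z\le\rho\le\rho_\lambda .
\end{equation}
In case \textup{(B)} we also have $\osc_{Q_{4\rho_z,\lambda}(z)}u\le16\lambda\rho_z$.
\end{lemma}

\begin{proof}
In case (A) we split the integral at the level $G=\mu\le\gamma\lambda$. By \eqref{volume} and $\dd\ge0$, the average in \eqref{top} is at most
\[
\frac\ee2\lambda^p+\frac{c\,\Psi(\mu,R)}{\delta^{4d+2}\lambda^{\dd}}\lambda^p\le\Big(\frac\ee2+cc_*\Big)\lambda^p .
\]
In case (B) we argue as in \cite{SS}. By \eqref{volume}, the rescaling at $(z,\rho_\lambda,\lambda)$ is bounded by $2c_*$ in $Q_2$. So Lemma \ref{L:cacc} bounds the average by $c(c_*^p+c_*^2)\lambda^p$. In both cases \eqref{top} holds for small $c_*\le\frac14$.

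At a.e.\ $z$ with $G(z)>\lambda$, the averages tend to $G(z)^p>\ee\lambda^p$ as $\rho\to0$. They are continuous in $\rho$. The largest $\rho_z\le\rho_\lambda$ at which the average equals $\ee\lambda^p$ satisfies \eqref{stop}, and $\rho_z<\rho_\lambda/112$ by \eqref{top}.

In case (B) put $\varrho_n=4^{-n}\rho_\lambda$. The inequality $\osc_{Q_{\varrho_n,\lambda}(z)}u\le\lambda\varrho_n$ holds for $n=0$, since $c_*\le\frac14$. Suppose that it holds for $n$, and that $\varrho_n\ge\rho_z$. By \eqref{stop}, Lemma \ref{L:osc} applies to the rescaling at $(z,\varrho_{n+1},\lambda)$ and gives the inequality for $n+1$. Finally, choose $n$ with $4\rho_z\le\varrho_n<16\rho_z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}]
Take $R=2$ and $\delta=1$. Since $\Psi(\mu,2)\to0$ as $\mu\to\infty$ and $\dd\ge0$, condition \eqref{start} holds for large $\mu$. Let $\lambda=\mu/\gamma$. By \eqref{top}, Lemma \ref{L:osc} applies to the rescaling at $(0,\rho_\lambda/4,\lambda)$. So $u$ is bounded near the origin, which corresponds to an arbitrary point of $\Omega$.
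\end{proof}

\subsection{Vitali covering argument}

\begin{lemma}\label{L:decay}
There is $\varepsilon_0=\varepsilon_0(\data)\in(0,1]$ with the following property. Assume the hypotheses of Theorem \ref{T:HI} or of Theorem \ref{T:CZ}. Then there are $\Lambda\ge1$, $K_*\ge2$ and $\theta,\delta_*,c>0$, with $\theta K_*^{q-p}<1$, such that \eqref{start} and $\delta\le\delta_*$ imply
\begin{equation}\label{decay}
\Psi(K_*\mu,R-\delta)\le\theta\,\Psi(\mu,R)+c\,\Theta(\mu).
\end{equation}
These constants depend only on $\data$, and for Theorem \ref{T:CZ} also on $q$ and $\omega$.
\end{lemma}

\begin{proof}
\textbf{Measurable coefficients.} Take $\Lambda=\delta_*=1$. Let $K$ be given by Lemma \ref{L:RH}, and put $\lambda=K\mu\ge\mu/\gamma$. By \eqref{engulf}, there are stopping points $z_i$ with radii $\rho_i$ such that the cylinders $Q_i=Q_{4\rho_i,\lambda}(z_i)\subset Q_R$ are disjoint, and the cylinders $Q_{28\rho_i,\lambda}(z_i)$ cover almost all of $Q_{R-\delta}\cap\{G>\lambda\}$.

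By Lemma \ref{L:stop}, the rescaling at $(z_i,\rho_i,\lambda)$ satisfies the hypotheses of Lemma \ref{L:RH} in both cases (A) and (B). Hence
\[
\int_{Q_{28\rho_i,\lambda}(z_i)}G^p\le c\lambda^p|Q_i|\le c\int_{Q_i\cap\{\mu<G\le K^2\mu\}}G^p+c\int_{Q_i\cap\{|F|>\mu\}}|F|^p .
\]
Summation over $i$ gives
\[
\Psi(K^2\mu,R-\delta)\le c_4\big(\Psi(\mu,R)-\Psi(K^2\mu,R)\big)+c\,\Theta(\mu).
\]
As $\Psi(K^2\mu,R)\ge\Psi(K^2\mu,R-\delta)$, this implies \eqref{decay} with $K_*=K^2$ and $\theta=c_4/(1+c_4)$. We choose $\varepsilon_0$ so that $\theta K_*^{\varepsilon_0}<1$.

\textbf{Continuous coefficients.} Let $m=q+1$ and $K\ge2$, and take $\Lambda,\omega_0$ from Lemma \ref{L:CZ}. Choose $\delta_*\le1$ with $\omega(2\sqrt d\,\delta_*)\le\omega_0$, and put $\lambda=\mu/\gamma$. This time select disjoint stopping cylinders $Q_i=Q_{\rho_i,\lambda}(z_i)$ such that the cylinders $Q_{7\rho_i,\lambda}(z_i)$ cover almost all of $Q_{R-\delta}\cap\{G>\lambda\}$.

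We have $112\rho_i<\rho_\lambda$ and $Q_{112\rho_i,\lambda}(z_i)\subset U_{\delta,\delta}(z_i)$. So by \eqref{stop} and \eqref{cont}, Lemma \ref{L:CZ} applies to the rescaling at $(z_i,7\rho_i,\lambda)$. It gives
\[
\int_{Q_{7\rho_i,\lambda}(z_i)\cap\{|Du|>K\lambda\}}|Du|^p\le c(\data,q)K^{p-q-1}\lambda^p|Q_i| .
\]
Since $\mu^p=\ee\lambda^p/2$, the equality in \eqref{stop} implies $\ee\lambda^p|Q_i|\le2\int_{Q_i\cap\{G>\mu\}}G^p$. We sum over $i$ and add the contribution of the set where $G=\Lambda|F|$. This gives
\[
\Psi(K\lambda,R-\delta)\le c_5K^{p-q-1}\Psi(\mu,R)+\Theta(\mu),\qquad c_5=c_5(\data,q).
\]
Thus \eqref{decay} holds with $K_*=K/\gamma$ and $\theta=c_5K^{p-q-1}$. We fix $K$ so large that $\theta K_*^{q-p}=c_5\gamma^{p-q}/K<1$.
\end{proof}

\subsection{Proofs of Theorems \ref{T:HI} and \ref{T:CZ} (completed)}
Constants may now depend on $q$, and for Theorem \ref{T:CZ} on $\omega$. We raise the level and shrink the cylinder simultaneously, which allows us to include $\dd=0$. For $\mu_0\ge1$ define
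\[
\mu_j=K_*^j\mu_0,\qquad\delta_j=c_0K_*^{-j(q-p)/(4d+2)},\qquad R_0=2,\qquad R_{j+1}=R_j-\delta_j,
\]
where $c_0\le\delta_*$ is so small that $\sum_j\delta_j\le1$. Put $a_j=K_*^{j(q-p)}\Psi(\mu_j,R_j)$. If \eqref{start} holds for $(\mu_j,R_j,\delta_j)$, then \eqref{decay} reads
\[
a_{j+1}\le\theta K_*^{q-p}a_j+c\,\mu_0^{p-q}\mu_j^{q-p}\Theta(\mu_j).
\]
Summing a geometric series under the integral gives $\sum_j\mu_j^{q-p}\Theta(\mu_j)\le c\int_{Q_2}|F|^q$. Since $\theta K_*^{q-p}<1$, we conclude that if \eqref{start} holds at all steps $j<n$, then
\begin{equation}\label{sum}
\sum_{j=0}^na_j\le X:=c_6\Big(\Psi(\mu_0,2)+\mu_0^{p-q}\int_{Q_2}|F|^q\Big),
\end{equation}
with $c_6\ge1$ independent of $n$ and $\mu_0$.

In case (A), \eqref{start} at step $n$ is the inequality $a_n\le c_*c_0^{4d+2}\mu_n^{\dd}$. By \eqref{sum} and induction, it holds for every $n$ provided that
\begin{equation}\label{mu0}
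X\le c_*c_0^{4d+2}\mu_0^{\dd}.
\end{equation}
This is true for large $\mu_0$, because $X\to0$ as $\mu_0\to\infty$ and $\dd\ge0$.

In case (B), the sequence $\delta_j\mu_j^{\min\{1,p/2\}}$ is increasing, since $q-p\le1$. So \eqref{start} holds at every step if
\begin{equation}\label{mu0B}
\mu_0=c\,(1+\|u\|_{L^\infty(Q_2)})^{\max\{1,2/p\}}
\end{equation}
with $c$ large.

In both cases \eqref{sum} now holds for all $n$. As $Q_1\subset Q_{R_j}$, we obtain
\begin{equation}\label{final}
\int_{Q_1}G^q\le\mu_0^{q-p}\int_{Q_1}G^p+\sum_{j\ge0}\mu_{j+1}^{q-p}\Psi(\mu_j,R_j)\le c\,\mu_0^{q-p}\int_{Q_2}G^p+c\int_{Q_2}|F|^q .
\end{equation}
This proves $Du\in L^q_{\rm loc}$. With \eqref{mu0B} it also proves the estimate in Theorem \ref{T:HI}(B). If $\dd>0$, then \eqref{mu0} is satisfied by
\[
\mu_0=c\max\Big\{\Big(1+\int_{Q_2}G^p\Big)^{1/\dd},\ \Big(\int_{Q_2}|F|^q\Big)^{1/(q-p+\dd)}\Big\}
\]
with $c$ large. The right side of \eqref{final} is then at most $c\mu_0^{q-p+\dd}$, and scaling back gives \eqref{estimate}. \qed

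\section{Proof of Theorem \ref{T:S}}
In this section $A(\xi)=|\xi|^{p-2}\xi$ and $\fa<0$. In particular $p\ne2$.

\textbf{Step 1: An explicit subsolution.} Define
\[
\phi=\begin{cases}
e^{v_1}-\varepsilon^2(t^2+|x|^2)\quad\text{on }\RR\times\RR^d\times B_1,&p>2,\\
1-C_0t-|x|^2-|v|^{p'}\quad\text{on }(0,1)\times\RR^d\times\RR^d,&p<2,
\end{cases}
\]
where $C_0=2+d(p')^{p-1}$. We claim that $T\phi\le\dv A(D\phi)$ on $\{\phi>0\}$. For $p>2$ we have $|T\phi|\le c\varepsilon$ there, while $\dv A(D\phi)\ge(p-1)e^{1-p}$, so it suffices to fix $\varepsilon$ small. For $p<2$ we have $T\phi\le2-C_0$ there, while $A(D\phi)=-(p')^{p-1}v$.

The function $U=\phi_+$ is Lipschitz and has bounded support. For fixed $(t,x)$, multiply the inequality by $\varphi\min\{1,nU\}$, integrate by parts in $v$, and let $n\to\infty$. We obtain, for a.e.\ $(t,x)$,
\begin{equation}\label{sub}
\int\big(\varphi\,TU+A(DU)\cdot D\varphi\big)\,dv\le0\qquad\text{for all }0\le\varphi\in W^{1,p}_0 .
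\end{equation}

For $j\ge0$ consider the boxes
\[
\mathcal B_j=\begin{cases}
(-2^j,2^j)^{1+d}\times B_{1/2},&p>2,\\
\big(\frac1{4C_0},\frac1{2C_0}\big)\times(-2^j,2^j)^{2d},&p<2 .
\end{cases}
\]
They satisfy $|\mathcal B_j|\ge4^j/c$. Choose $\psi_j\in C_c^\infty(\mathcal B_j)$ with integral one and $0\le\psi_j\le c/|\mathcal B_j|$, in such a way that $\beta_0:=\int U\psi_0>0$. By Lemma \ref{L:glue} and H\"older's inequality, there are $\gamma_j\in(0,1)$ such that every solution $w$ of \eqref{model} in $\mathcal B_j$ satisfies
\begin{equation}\label{lower}
\int w(\psi_0-\psi_j)\ge\frac{\beta_0}2\quad\Longrightarrow\quad\int_{\mathcal B_j}|Dw|^p\ge\gamma_j .
\end{equation}
Put $m_j=2^{-j-1}\gamma_j$.

\textbf{Step 2: Superposition.} For $k>1$ let $\mathcal D_k=\mathcal D_{r,\tau}$, with $r,\tau$ given by \eqref{param} for $\sigma=1$. Its Jacobian is $k^{\fa-s}$. Define
\[
\begin{array}{lll}
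\Sigma=\{(t,x,0):\frac14<t<\frac34,\ x\in B_1\},&\pi(z)=(t,x,0),&\text{if }p>2,\\[2pt]
\Sigma=\{(0,x,v):x,v\in B_{1/2}\},&\pi(z)=(0,x-tv,v),&\text{if }p<2 .
\end{array}
\]
Let $\ell_k=\tau$ if $p>2$ and $\ell_k=r$ if $p<2$; the other parameter equals $1$. Then $\ell_k^{\dim\Sigma}=k^{\fa-s}$, and
\begin{equation}\label{proj}
\pi(z\circ\mathcal D_ky)=z+\ell_k\pi(y)\qquad\text{for }z\in\Sigma .
\end{equation}

Fix disjoint relatively open cubes $\Sigma_j\subset\Sigma$, $j\ge1$. By \eqref{proj}, for large $k$ there are at least $c(j)k^{s-\fa}$ points $z\in\Sigma_j$ for which the sets $z\circ\mathcal D_k(\mathcal B_j\cup\supp U)$ have disjoint images under $\pi$, all contained in $\Sigma_j$. For large $k$ this number exceeds $\lceil2^{-j}k^{-\fa}\rceil$. Since $\fa<0$, we can therefore choose $k_j\ge j$, integers $n_j$, and $n_j$ such points $z_{ij}$, with
\begin{equation}\label{count}
2^{-j}\le n_jk_j^{\fa}\le2^{1-j},\qquad k_j^{-s}|\mathcal B_j|\le m_j^{\,j}.
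\end{equation}
The sets $E_{ij}=z_{ij}\circ\mathcal D_{k_j}\mathcal B_j$ are disjoint and lie in one compact set $\mathcal C\subset\mathcal O$. By \eqref{count}, the union $E_j=\bigcup_iE_{ij}$ has measure at most $m_j^{\,j}$.

Define $U_{ij}$ on $\mathcal O$ by $U_{ij}(z_{ij}\circ\mathcal D_{k_j}y)=k_jU(y)$. By \eqref{param2}, $U$ is the rescaling of $U_{ij}$ at $(z_{ij},r,\lambda)$. So $U_{ij}$ satisfies \eqref{sub}, and
\[
\sup_t\|U_{ij}(t)\|_{L^2_{x,v}}^2+\int_{\mathcal O}\big(U_{ij}^s+|DU_{ij}|^p+|TU_{ij}|^{s'}\big)\le ck_j^{\fa}.
\]
These functions have disjoint supports, and $\sum_jn_jk_j^{\fa}<\infty$. Hence $\underline u=\sum_{i,j}U_{ij}$ belongs to $L^\infty_tL^2_{x,v}\cap L^s(\mathcal O)$, with $D\underline u\in L^p$ and $T\underline u\in L^{s'}$. Moreover
\begin{equation}\label{sub2}
\int_{\mathcal O}\big(\varphi\,T\underline u+A(D\underline u)\cdot D\varphi\big)\le0\qquad\text{for }0\le\varphi\in L^s\cap L^p_{t,x}W_0^{1,p}(B_1).
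\end{equation}

\textbf{Step 3: A solution above $\underline u$.} Let $f$ be given by Lemma \ref{L:exist} for $\mathcal A(z,\xi)=A(D\underline u+\xi)$ and $g=-T\underline u$. Then $u=\underline u+f$ solves \eqref{model} in $\mathcal O$ and belongs to the stated spaces. Let $\tilde f=\min\{f,0\}$. Combining \eqref{identity} with \eqref{sub2} for $\varphi=-\chi\tilde f$, we get
\[
\frac12\int_{\mathcal O}\tilde f^2+\int_{\{f<0\}}\chi\,\big(A(Du)-A(D\underline u)\big)\cdot(Du-D\underline u)\le0 .
\]
So $u\ge\underline u\ge0$. As $k_j\to\infty$, the function $u$ is not essentially bounded on $\mathcal C$.

\textbf{Step 4: The gradient.} The functions $u_{ij}(y)=k_j^{-1}u(z_{ij}\circ\mathcal D_{k_j}y)$ solve \eqref{model} in $\mathcal B_j$. They satisfy $u_{ij}\ge U$ and
\[
\int_{\mathcal B_j}u_{ij}^s=k_j^{-\fa}\int_{E_{ij}}u^s,\qquad\int_{\mathcal B_j}|Du_{ij}|^p=k_j^{-\fa}\int_{E_{ij}}|Du|^p .
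\]
By \eqref{count}, the mean over $i$ of $\int_{\mathcal B_j}u_{ij}^s$ is at most $2^j\|u\|_s^s$. So for at least half of the indices $i$, this integral is at most $2^{j+1}\|u\|_s^s$. For these indices,
\[
\int u_{ij}\psi_j\le c\,2^{-j/s}\|u\|_s,\qquad\int u_{ij}\psi_0\ge\beta_0 .
\]
Thus \eqref{lower} applies to them once $j$ is large, and
\[
\int_{E_j}|Du|^p\ge\tfrac12n_jk_j^{\fa}\gamma_j\ge m_j .
\]
If $Du$ belonged to $L^q(\mathcal C)$ for some $q>p$, H\"older's inequality would give
\[
m_j\le\|Du\|_{L^q(\mathcal C)}^p\,m_j^{\,j(1-p/q)}
\]
for all large $j$. This is impossible, since $m_j\to0$. \qed

\end{document}
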